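\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\indi}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{The range of Poisson statistics for heavy tailed Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $n\times n$ real symmetric matrices whose independent entries have a regularly varying density with tail exponent $0<\alpha<4$. Auffinger, Ben Arous and P\'ech\'e proved Poisson convergence for a bounded number of top eigenvalues. We prove Poisson statistics, on the scale of the mean spacing, at all lower energies separated from the bulk at which that spacing diverges. For $\alpha\le1$ and for $\alpha>3$ the spacing diverges at every such energy. For $1<\alpha<3$ the result reaches the eigenvalue of rank $n^{2/(\alpha+1)+o(1)}$. This exponent is optimal: for smooth densities, the eigenvalues between that threshold and the bulk have GOE statistics.
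\end{abstract}
\maketitle

\section{Introduction and Notation}

This paper determines how far down the spectrum of a heavy tailed symmetric matrix the eigenvalues remain Poissonian. Auffinger, Ben Arous and P\'ech\'e \cite{ABP}, extending a theorem of Soshnikov \cite{Sos}, obtained a Poisson limit for a bounded number of top eigenvalues when the tail exponent is less than $4$. We obtain one in a polynomially large part of the spectrum. We also show where this part ends: either at the bulk, or at a transition to GOE statistics which takes place well outside the bulk.

Let $A$ be an $n\times n$ real symmetric matrix with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. The entries $(a_{xy})_{x\le y}$ are independent copies of a variable $a$ with a density $f$ such that
\begin{equation}\label{hyp}
g(x):=f(x)+f(-x)=L(x)x^{-1-\alpha},\qquad \lim_{x\to+\infty}\frac{f(x)}{g(x)}\ \text{ exists}.
\end{equation}
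Here $0<\alpha<4$ and $L$ is slowly varying. We assume $\E a=0$ if $\alpha>1$, and $\E a^2=1$ if $\alpha>2$. Choose $b_n$ with $\frac{n^2}{2}\Pro(|a|>b_n)\to1$. Theorem 1 of \cite{ABP} states that $\sum_j\delta_{\lambda_j/b_n}$ converges on $(0,\infty)$ to the Poisson process of intensity $\alpha x^{-1-\alpha}$.

To describe the spectrum below the scale $b_n$, put
\[
\theta(\lambda)=\begin{cases}\lambda,&\alpha\le2,\\ \frac12\big(\lambda+\sqrt{\lambda^2-4n}\big),&\alpha>2,\end{cases}
\qquad\qquad
\rho(\lambda)=\frac{n^2}{2}\,g(\theta(\lambda))\,\theta'(\lambda).
\]
We shall see that an entry of modulus $\theta(\lambda)$ creates an eigenvalue near $\lambda$, and that $\rho(\lambda)$ is the density of eigenvalues. A sequence of energies $E=E_n$ is called \emph{admissible} if $E/b_n\to0$ and, for some fixed $\epsilon>0$,
\[
E\ge n^{1/\alpha+\epsilon}\quad(\alpha\le2),\qquad\qquad E\ge(2+\epsilon)\sqrt n\quad(\alpha>2).
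\]
These inequalities separate $E$ from the bulk. We write $\rho=\rho(E)$. Since $E\rho\asymp n^2\Pro(|a|>E)$, the condition $E/b_n\to0$ is equivalent to $E\rho\to\infty$. The local eigenvalue process at $E$ is
\[
\mathcal P_n=\sum_j\delta_{\rho(\lambda_j-E)}.
\]

\begin{theorem}\label{poisson}
Assume \eqref{hyp} with $0<\alpha<4$. Let $E$ be admissible and suppose that $\rho\to0$. Then $\mathcal P_n$ converges in distribution to the Poisson process of intensity $1$ on $\R$.

Moreover, for fixed $l,\gamma>0$, the following holds with probability tending to one. Every unit eigenvector $\psi$ with eigenvalue in $[E-l/\rho,E+l/\rho]$ has two coordinates whose squares are within $\gamma$ of $1/(2\theta'(E))$.
\end{theorem}

When $E/\sqrt n\to\infty$ we have $\theta'(E)\to1$, so these two coordinates carry asymptotically all the mass. The condition $\rho\to0$ says that the mean spacing is much larger than a typical entry. The next theorem shows that it cannot be relaxed by any power of $n$. We denote by $\mathrm{Sine}_1$ the bulk limit of the GOE, normalized to have intensity $1$.

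\begin{theorem}\label{goe}
Assume \eqref{hyp}, and that $f$ is smooth with $|f^{(k)}|\le C_kf$ for every $k$. Let $E$ be admissible and suppose that $\rho\ge n^{\epsilon}$ for some $\epsilon>0$. Then $\mathcal P_n$ converges in distribution to $\mathrm{Sine}_1$.
\end{theorem}

Student laws and symmetric stable laws satisfy the smoothness assumption. Because $\rho\asymp n^2L(E)E^{-1-\alpha}$, the two theorems give the following picture.

\begin{corollary}\label{cor}
Assume \eqref{hyp}, let $E$ be admissible, and fix $\epsilon>0$.
\begin{enumerate}
\item[(a)] If $0<\alpha\le1$ or $3<\alpha<4$, the limit of $\mathcal P_n$ is Poisson.
\item[(b)] If $1<\alpha\le3$ and $E\ge n^{2/(\alpha+1)+\epsilon}$, the limit is Poisson. When $L$ is bounded at infinity, $E/n^{2/(\alpha+1)}\to\infty$ is enough.
\item[(c)] If $1<\alpha<3$, $E\le n^{2/(\alpha+1)-\epsilon}$ and $f$ is as in Theorem \ref{goe}, the limit is $\mathrm{Sine}_1$.
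\end{enumerate}
\end{corollary}

Measured by the rank $E\rho$, Poisson statistics therefore extend from $O(1)$ in \cite{ABP} to $n^{1-\epsilon}$ for $\alpha\le1$, to $n^{2/(\alpha+1)-\epsilon}$ for $1<\alpha\le3$, and to $n^{2-\alpha/2+o(1)}$ for $\alpha>3$. Unlike \cite{ABP}, we assume a density. Some local assumption is natural here: a regularly varying tail allows atoms, and then the entries themselves need not be locally Poissonian below $b_n$.

Much has been learned about the top of the spectrum since \cite{ABP}. Lee and Yin \cite{LY} showed that the Tracy--Widom law holds exactly when $x^4\Pro(|a|>x)\to0$. Diaconu \cite{Dia} and Han \cite{Han} treated the critical tail $\alpha=4$. The Poisson limit was extended to band matrices, with localization of the top eigenvectors, in \cite{BGP}, and to dependent entries in \cite{BCHJ}. These limit laws concern a bounded number of eigenvalues. For sparse Erd\H os--R\'enyi graphs, Poisson statistics near the spectral edge are proved in \cite{ADK}.

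Inside the bulk, GOE statistics are due to Aggarwal \cite{Agg} for $\alpha>2$. Aggarwal, Lopatto and Yau \cite{ALY} proved them at fixed nonzero multiples of $n^{1/\alpha}$ for $1<\alpha<2$, and at small multiples for almost all $\alpha<1$. Localization on that scale for $\alpha<1$ is studied in \cite{BG,ABL}. To our knowledge, the local statistics between the bulk and the scale $b_n$ had not been established for any $\alpha$.

Comparing the spacing with a typical entry is a familiar heuristic in physics, both for L\'evy matrices \cite{TBT} and for Rosenzweig--Porter models \cite{BT}. For $1<\alpha<2$, Monthus \cite{Mon} predicted that the eigenvectors of the top $n^{3/(2+\alpha)}$ eigenvalues are localized. The transition in Corollary \ref{cor} has a different exponent. Since $2/(\alpha+1)<3/(2+\alpha)$, the eigenvalues in the lower part of that range have GOE statistics.

The main tool behind both theorems also yields a local law down to the optimal scale, valid on both sides of the transition. Let $N(I)$ be the number of eigenvalues of $A$ in $I$.

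\begin{theorem}\label{local}
Assume \eqref{hyp}. Let $E$ be admissible, and let $I=I_n$ be an interval containing $E$ with $|I|=o(E)$. For $0<\gamma<1$ there are $c_\gamma,C_\gamma>0$, depending only on $\gamma$, such that for every $D$ and all large $n$,
\[
\Pro\big(\,|N(I)-\rho|I||\ge\gamma\rho|I|\,\big)\le C_\gamma e^{-c_\gamma\rho|I|}+n^{-D}.
\]
\end{theorem}

We do not treat the critical window in which $\rho$ lies between a constant and $n^{o(1)}$. Nor do we treat the conjectured Poisson statistics at large fixed multiples of $n^{1/\alpha}$ for $\alpha<1$, or sample covariance matrices.

The proof in \cite{ABP} matches eigenvalues with entries. At our depth the error in such a matching can be far larger than the spacing, so we argue differently. We attribute each eigenvalue to the large entries, and change variables from an entry to the eigenvalue it creates. The resulting identity is an exact form of Wegner's averaging \cite{Weg}, with the large entries dilated as in Klopp's treatment of non-monotone models \cite{Klo}. It gives an approximate bounded size bias coupling, which implies concentration in the manner of \cite{GG}. When $\rho\to0$ it gives the identity that characterizes the Poisson law in Chen's method \cite{Chen}.

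Other ingredients are borrowed too. The truncation comes from \cite{ABP}, and the relation $\lambda=\theta+n/\theta$ from finite rank deformations \cite{CDF,Dia}. Fractional moments of the resolvent go back to \cite{AM}, and to \cite{BG} for L\'evy matrices. Theorem \ref{goe} uses the reverse heat flow of \cite{EPRSY} and the universality theorem of \cite{LSY}.

Section \ref{trunc} contains the truncation. Section \ref{count} proves the counting identity and Theorem \ref{local}. Theorem \ref{poisson} is proved in Section \ref{large} for $2<\alpha<4$, and the one further estimate needed for $0<\alpha\le2$ is in Section \ref{small}. Section \ref{sine} proves Theorem \ref{goe}.

Throughout, $E$ is admissible and $n$ is large. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-D})$ for every $D$. The symbols $o_P$ and $O_P$ refer to convergence and boundedness in probability. We write $M_U$ for the principal submatrix of $M$ indexed by $U$. Standard facts on regular variation \cite{BGT} are used without comment.

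\section{Truncation}\label{trunc}

In this section and the next, the entries may have densities depending on $n$, one off the diagonal and one on it. We require only that both equal $(1+o(1))f$ uniformly on $\R$, and that they are centered if $\alpha>1$. We still denote them by $f$. This generality is needed in Section \ref{sine}.

Fix $0<c_0\le1/4$, with $(1-2c_0)E\ge2\sqrt n$ if $\alpha>2$, and set
\[
J=[(1-c_0)E,(1+c_0)E],\qquad J_0=[(1-c_0/2)E,(1+c_0/2)E].
\]
On $J$ we have $\theta\asymp E$, $\theta'\asymp1$ and $\rho(\lambda)\asymp\rho\asymp n^2g(E)$.

Let $T=n^\beta$, where $1/\alpha<\beta<1/2$ if $\alpha>2$, and $1/\alpha<\beta<1/\alpha+\epsilon$ if $\alpha\le2$. For some $\kappa\in(0,1)$,
\begin{equation}\label{scales}
T\le n^{-\kappa}E,\quad n^{-2}\le\Pro(|a|>T)\le n^{-1-\kappa},\quad E\rho\le n^{1-\kappa},\quad n\,|\E a\indi_{|a|\le T}|\le T.
\end{equation}
The last bound holds because the truncated mean is at most $T^{1-\alpha+o(1)}$ in modulus. For $\alpha>1$ this uses the centering.

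Write $A=A_1+A_2$, where $A_1$ keeps the entries of modulus at most $T$. Let $\mathcal G$ be the graph on $\{1,\dots,n\}$, with loops allowed, formed by the nonzero entries of $A_2$. Let $S$ be the set of endpoints of its edges. Put $R_1(\lambda)=(\lambda-A_1)^{-1}$.

\subsection{The resolvent of $A_1$}
Besides Wigner's theorem we use three standard results.
\begin{itemize}
\item \emph{Matrix Bernstein inequality} \cite{Tro}. Let $Y_i$ be independent centered matrices with dimensions at most $n$ and norms at most $u$. If $\sum\E Y_iY_i^t$ and $\sum\E Y_i^tY_i$ have norm at most $v^2$, then $\|\sum Y_i\|\le(u+v)\log^2n$ w.o.p.
\item \emph{Talagrand's inequality} \cite{Tal}. A convex $1$-Lipschitz function of independent variables bounded by $u$ has subgaussian tails on the scale $u$ around its median.
\item \emph{Vu's bound} \cite{Vu}. A symmetric matrix with independent centered entries of variance $1+o(1)$, bounded by $n^{1/2-c}$ with $c>0$, has norm at most $(2+o(1))\sqrt n$ with probability tending to one. By Talagrand's inequality this holds w.o.p.
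\end{itemize}

\begin{lem}\label{structure}
For every $D$ there is $K$ such that the following hold with probability at least $1-n^{-D}$, with deterministic error bounds.
\begin{enumerate}
\item[(a)] Every component of $\mathcal G$ has at most $K$ vertices, and $|S|\le n^{1-\kappa/2}$.
\item[(b)] $\|A_1\|=o(E)$ if $\alpha\le2$, and $\|A_1\|\le(2+o(1))\sqrt n$ if $\alpha>2$.
\item[(c)] For $U=S$ and for every set $U$ of two vertices,
\[
\sup_{\lambda\in J}\|R_1(\lambda)_U-\theta(\lambda)^{-1}I\|=o(1/E).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The expected number of trees on $K+1$ vertices in $\mathcal G$ is $O(n^{1-\kappa K})$. The expected number of edges is at most $n^{1-\kappa}$. Together with Chernoff's bound, this gives (a).

If $\alpha\le2$, then $n\E a^2\indi_{|a|\le T}\le T^2$. Bernstein's inequality and \eqref{scales} give $\|A_1\|\le CT\log^2n=o(E)$ w.o.p. This proves (b) and (c).

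Let $\alpha>2$. Replace each entry of $A$ of modulus greater than $T$ by an independent sample conditioned to have modulus at most $T$, and subtract the means. The resulting matrix $X$ is independent of $\mathcal G$. Its entries are independent, centered and bounded by $2T$, with variance $1+o(1)$. Under (a) we have $\|X-A_1\|=O(T)=o(\sqrt n)$, so Vu's bound gives (b).

It remains to prove (c) w.o.p.\ with $X$ in place of $A_1$, for a deterministic set $U$ with $|U|\le n^{1-\kappa/2}$. We may also fix $\lambda$, since the resolvent has derivative $O(E^{-2})$ on $J$ and a grid of $n$ points suffices. Let $B$ be the $U^c\times U$ block of $X$, with columns $b_x$, and let $Q=(\lambda-X_{U^c})^{-1}$. Then $Q$ is independent of $B$, and
\begin{equation}\label{schur}
\big((\lambda-X)^{-1}\big)_U=(\lambda-X_U-B^tQB)^{-1}.
\end{equation}
All the following estimates hold w.o.p. We have $0\le Q\le C/E$, and $\|X_U\|=o(\sqrt n)$ by Bernstein's inequality. Wigner's theorem and the bounded difference concentration of the spectral distribution give $\Tr Q=n/\theta(\lambda)+o(n/E)$. Talagrand's inequality for $\|Q^{1/2}b_x\|$ then shows that each diagonal entry of $B^tQB$ is $n/\theta(\lambda)+o(n/E)$.

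For the other entries, take disjoint $U',U''\subset U$, and let $B',B''$ consist of the corresponding columns of $B$. Condition on $Y=QB''$, which has rank at most $|U|$ and norm at most $C\sqrt n/E$. Then $B'^tY$ is a sum of independent centered matrices, one for each entry of $B'$. Bernstein's inequality applies with $u=2T\|Y\|$ and $v^2=2|U|\|Y\|^2$, and gives
\[
\|B'^tQB''\|\le C\big(T+\sqrt{|U|}\big)\frac{\sqrt n}{E}\log^2n .
\]
Halving $U$ repeatedly writes the off-diagonal part of $B^tQB$ as a sum of $O(\log n)$ block diagonal matrices whose blocks obey this bound. Its norm is therefore $o(n/E)$. Since $n/E\le E$ and $\lambda-n/\theta=\theta$, the matrix inverted in \eqref{schur} is $\theta(\lambda)I+o(E)$.
\end{proof}

Fix $D\ge10$, and let $\Omega$ be the set of matrices satisfying (a)--(c). It is invariant under relabelling the vertices, and membership depends only on $A_1$ and $\mathcal G$. On $\Omega$ we have $\|R_1(\lambda)\|\le C/E$ for $\lambda\in J$.

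\subsection{The energy carried by the large entries}
Fix a small $\delta\in(0,1/8)$. Call an entry \emph{large} if its modulus exceeds $\delta E$, and let $A_3$ keep the large entries. For a unit eigenvector $\psi$ of $A$, put $W(\psi)=\langle\psi,A_3\psi\rangle$.

\begin{lem}\label{energy}
If $A\in\Omega$ and $\psi$ has eigenvalue $\lambda\in J$, then
\[
W(\psi)=\frac{\theta(\lambda)}{\theta'(\lambda)}\big(1+O(K\delta)\big).
\]
The implied constant does not depend on $K$ or $\delta$.
\end{lem}

\begin{proof}
Let $v$ be a unit vector supported on $S$. The function $\langle v,R_1(\lambda)v\rangle-1/\theta(\lambda)$ is $o(1/E)$ on $J$, and its second derivative is $O(E^{-3})$. Hence its first derivative is $o(E^{-2})$. That is, $\langle v,R_1^2v\rangle=(1+o(1))\theta'/\theta^2$, uniformly in $v$.

The vector $\chi=A_2\psi$ is supported on $S$, and $\psi=R_1(\lambda)\chi$. Thus
\[
1=(1+o(1))\|\chi\|^2\frac{\theta'}{\theta^2},\qquad
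\langle\psi,A_2\psi\rangle=\langle\chi,R_1\chi\rangle=(1+o(1))\frac{\|\chi\|^2}{\theta}=(1+o(1))\frac{\theta}{\theta'}.
\]
Finally $\|A_2-A_3\|\le K\delta E$ by Lemma \ref{structure}(a).
\end{proof}

We take $\delta$ so small that $W(\psi)\asymp E$. From now on constants $C$ may depend on $D$ and $\delta$, but those implied by $O(K\delta)$ do not.

\section{Counting eigenvalues when $0<\alpha<4$}\label{count}

\subsection{A change of variables}
For $e=\{x,y\}$, possibly with $x=y$, let $A^{e,t}$ be $A$ with the entry $a_e=a_{xy}=a_{yx}$ replaced by $t$. Put $d_e(\psi)=2\psi(x)\psi(y)$ if $x\ne y$, and $d_e(\psi)=\psi(x)^2$ otherwise. This is the derivative in $t$ of a simple eigenvalue with unit eigenvector $\psi$. Define
\[
\mathcal T_e(\lambda)=\{t\in\R:\ |t|>\delta E,\ A^{e,t}\in\Omega,\ \det(\lambda-A^{e,t})=0\}.
\]
If $\lambda$ is not an eigenvalue of $A$, the determinant is a nonzero polynomial in $t$ of degree at most two, so $|\mathcal T_e(\lambda)|\le2$. Almost surely $A$ has simple spectrum. The discriminant of $A^{e,t}$ is then a nonzero polynomial in $t$, and only finitely many $t$ give a multiple eigenvalue.

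For almost every $\lambda\in J$ and each $t\in\mathcal T_e(\lambda)$, we may therefore set
\[
w_e(\lambda,t)=\frac{t\,f(t)\,\operatorname{sgn}d_e(\psi)}{W(\psi)},
\]
where $\psi$ and $W(\psi)$ refer to the eigenvalue $\lambda$ of $A^{e,t}$. Since $|t|f(t)\le CEg(E)$ for $|t|>\delta E$, Lemma \ref{energy} gives
\begin{equation}\label{wbound}
|w_e(\lambda,t)|\le C\rho/n^2.
\end{equation}

\begin{prop}\label{identity}
For every bounded measurable function $h$,
\begin{equation}\label{main}
\E\Big[\indi_{A\in\Omega}\sum_{\lambda_j\in J}h(\lambda_j,A)\Big]
=\E\int_J\sum_e\sum_{t\in\mathcal T_e(\lambda)}w_e(\lambda,t)\,h(\lambda,A^{e,t})\,d\lambda .
\end{equation}
\end{prop}

\begin{proof}
Let $\psi_j$ be the eigenvector of $\lambda_j$. Multiply the $j$-th term on the left by
\[
1=\sum_e\indi_{|a_e|>\delta E}\,\frac{a_e\,d_e(\psi_j)}{W(\psi_j)}.
\]
In the term indexed by $e$, fix the other entries and integrate over $t=a_e$ against $f(t)\,dt$. The map $t\mapsto\lambda_j(A^{e,t})$ is Lipschitz, with derivative $d_e(\psi_j)$ almost everywhere. The area formula for this map, summed over $j$, gives the term indexed by $e$ on the right. The same computation with absolute values, together with \eqref{wbound}, shows that all terms are integrable.
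\end{proof}

A first consequence is the Wegner estimate
\begin{equation}\label{wegner}
\E N(I)\le C\rho|I|+n^{1-D},\qquad I\subset J.
\end{equation}
Next, $A^{e,t}-A$ has at most one positive and one negative eigenvalue. So replacing $A$ by $A^{e,t}$ changes the eigenvalue counting function by at most $1$, and $N(I)$ by at most $2$. Let $I\subset J$ have length $1/\rho$, and take $h=\indi_{\lambda\in I}\indi_{N(I)\ge k}$ in \eqref{main}. We get
\[
k\,\Pro(N(I)\ge k)\le C\,\Pro(N(I)\ge k-2)+n^{1-D}.
\]
Iterating over $k\ge2C$ gives
\begin{equation}\label{crude}
\Pro(N(I)\ge\log^2n)\le Cn^{1-D}.
\end{equation}

\subsection{Evaluating the weights}
Put $R(\lambda)=(\lambda-A)^{-1}$ and $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Given a sequence $\varepsilon_n\to0$, call $(e,\lambda)$ \emph{good} if $e$ is off the diagonal and
\[
|a_e|\le T,\qquad \|R(\lambda)_e-\theta(\lambda)^{-1}I\|\le\varepsilon_n/E,\qquad A^{e,t}\in\Omega\ \text{ for all }|t|>T.
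\]

\begin{lem}\label{good}
{\rm(a)} If $(e,\lambda)$ is good and $\lambda\in J_0$, then $\mathcal T_e(\lambda)=\{t_+,t_-\}$ with $t_\pm=\pm(1+o(1))\theta(\lambda)$. Both weights are nonnegative, and
\[
w_e(\lambda,t_+)+w_e(\lambda,t_-)=\frac{2\rho(\lambda)}{n^2}\big(1+O(K\delta)\big).
\]
{\rm(b)} For a suitable deterministic $\varepsilon_n\to0$, there is an event $\Omega_*$ of probability at least $1-n^{5-D}$ on which
\[
\sum_e\big|\{\lambda\in I:(e,\lambda)\text{ is not good}\}\big|=o(n^2|I|),
\]
uniformly over intervals $I\subset J_0$ with $|I|\ge1/\rho$.
\end{lem}

\begin{proof}
(a) The number $\lambda$ is an eigenvalue of $A^{e,t}$ exactly when the $2\times2$ matrix
\begin{equation}\label{Mt}
M_t(\lambda)=(R(\lambda)_e)^{-1}-(t-a_e)\sigma=\theta(\lambda)I-t\sigma+o(E)
\end{equation}
is singular. The restriction of the eigenvector to $e$ is then a nonzero null vector of $M_t(\lambda)$. The error in \eqref{Mt} is real symmetric and does not depend on $t$. So there are two real roots $t_\pm=\pm(1+o(1))\theta$, with null vectors $(1,\pm1)+o(1)$. In both cases $t\operatorname{sgn}d_e(\psi)=|t|$. By \eqref{hyp}, $f(t_+)+f(t_-)=(1+o(1))g(\theta)$. Now apply Lemma \ref{energy}.

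(b) Whether $A^{e,t}$ belongs to $\Omega$ is the same for all $|t|>T$, and is independent of $a_e$. The probability that it does not is thus at most $n^{-D}/\Pro(|a_e|>T)\le n^{2-D}$. Let $\Omega_*$ be the event that $A\in\Omega$, that $A^{e,t}\in\Omega$ for all $e$ and $|t|>T$, and that each subinterval of $J$ of length $1/\rho$ contains at most $3\log^2n$ eigenvalues. By \eqref{crude} and a union bound, $\Omega_*$ has the required probability.

On $\Omega_*$, discard those $\lambda\in I$ that lie within $n^{-\kappa/4}/\rho$ of the spectrum. They have measure $o(|I|)$. For every other $\lambda\in I$,
\[
\sum_{\lambda_j\in J}\frac1{|\lambda-\lambda_j|}\le C\rho\,(n^{\kappa/4}+\log n)\log^2n\le\frac{n^{1-\kappa/2}}{E}.
\]
The matrix $Y=R(\lambda)-R_1(\lambda)$ has rank at most $|S|$. It is the sum of $R(\lambda)\indi_J(A)$, whose trace norm we just bounded, and of a matrix of operator norm $O(1/E)$. The triangle inequality for the sum of the $|S|$ largest singular values gives $\Tr|Y|\le Cn^{1-\kappa/2}/E$.

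Hence $|Y|_{xx}\le n^{-\kappa/4}/E$ for all but $o(n)$ vertices $x$. For $e=\{x,y\}$ we have $\|Y_e\|\le|Y|_{xx}+|Y|_{yy}$. By Lemma \ref{structure}(c), every pair of distinct vertices outside $S$ and outside this exceptional set is good.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
Put $\mu=\rho|I|$. We may assume $\mu\ge1$. On $I$ we have $\rho(\lambda)=(1+o(1))\rho$. Choose $\delta$ small in terms of $K$ and $\gamma$. By Lemma \ref{good} and \eqref{wbound}, on $\Omega_*$ the positive weights in \eqref{main}, integrated over $\lambda\in I$, have total mass within $\gamma\mu/8$ of $\mu$. The negative weights have total mass at most $\gamma\mu/8$.

Write $p_k=\Pro(N(I)\ge k)$ and $q_k=\Pro(N(I)\le k)$. Apply \eqref{main} to $\indi_{\lambda\in I}\indi_{N(I)\ge k}$ and to $\indi_{\lambda\in I}\indi_{N(I)\le k}$. Since changing one entry moves $N(I)$ by at most $2$, we get for real $k\ge0$
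\begin{align*}
kp_k&\le(1+\gamma/8)\mu\,p_{k-2}+C\mu n^{5-D},\\
kq_k&\ge(1-\gamma/8)\mu\,q_{k-2}-(\gamma/8)\mu\,q_{k+2}-C\mu n^{5-D}.
\end{align*}
So there is $r<1$, depending only on $\gamma$, such that
\begin{align*}
p_k&\le r\,p_{k-2}+Cn^{5-D}&&\text{for }k\ge(1+\gamma/2)\mu,\\
q_{k-2}&\le r\,q_{k+2}+Cn^{5-D}&&\text{for }0\le k\le(1-\gamma/2)\mu.
\end{align*}
Starting from $p_{(1+\gamma)\mu}$ and $q_{(1-\gamma)\mu}$, each inequality can be iterated at least $\gamma\mu/8-1$ times. As $D$ is arbitrary, the theorem follows.\qed

\section{Poisson statistics when $2<\alpha<4$}\label{large}

In this section and the next, $\rho\to0$ and $D=10$. Let $e=\{1,2\}$ and write
\[
A=\begin{pmatrix}A_e&B^t\\B&A'\end{pmatrix},\qquad R'(z)=(z-A')^{-1},\qquad\Pi=\indi_J(A'),\qquad z_0=E+i/\rho.
\]
The following lemma says that two new rows barely interact with the eigenvectors of $A'$ near $E$.

\begin{lem}\label{coupling}
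For $0<\alpha<4$ we have $\|\Pi R'(z_0)B\|=o_P(1)$ and $\|B\|=O_P(E)$. If $\alpha\le2$, then $\|B\|=o_P(E)$.
\end{lem}

\subsection{Proof of Lemma \ref{coupling} when $2<\alpha<4$}
Clearly $\|B\|=O_P(\sqrt n)$. Let $\lambda_j'$ be the eigenvalues of $A'$. By interlacing and \eqref{wegner}, a subinterval of $J$ of length $1/\rho$ contains on average at most $C$ of them. Since $B$ is independent of $A'$ and has centered entries of variance one,
\[
\E\|\Pi R'(z_0)B\|^2\le2\,\E\sum_{\lambda_j'\in J}|z_0-\lambda'_j|^{-2}\le C\rho^2\to0.\qed
\]

\subsection{Proof of Theorem \ref{poisson}}
We deduce the theorem from Lemma \ref{coupling}, by an argument valid for all $0<\alpha<4$. Let $\varphi\ge0$ be a $C^1$ function supported in $[-l,l]$, where $l\ge1$, and put
\[
\xi(A)=\sum_j\varphi(\rho(\lambda_j-E)).
\]
Let $u$ be uniform on $[-l,l]$ and independent of $A$, and set $\lambda=E+u/\rho$. By Lemma \ref{good}(b) and exchangeability, $(e,\lambda)$ is good with probability $1-o(1)$. We claim that on this event
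\begin{equation}\label{insert}
\xi(A^{e,t_\pm})=\xi(A)+\varphi(u)+o_P(1).
\end{equation}
In words, the new entry inserts a point at $u$ and leaves the other points in place.

\medskip\noindent\emph{Step 1: the Schur complement is almost affine.}
Define
\[
M_t(z)=z-(A^{e,t})_e-B^tR'(z)B,\qquad H=I+B^t(1-\Pi)R'(E)^2B,
\]
where $B^t$ is the transpose of $B$. The first definition agrees with \eqref{Mt} at $z=\lambda$. The matrix $H$ is real symmetric, with $H\ge I$ and $\|H\|=O_P(1)$.

Fix a nonreal $\zeta$ and put $z=E+\zeta/\rho$. The matrix $A'$ has $O_P(1)$ eigenvalues within $2l/\rho$ of $E$, and $u$ is uniform. So $1/(\rho\min_j|\lambda-\lambda_j'|)=O_P(1)$. For $z_1\in\{z,\lambda\}$ it follows that
\[
\|\Pi R'(z_1)B\|\le\max_j\frac{|z_0-\lambda'_j|}{|z_1-\lambda'_j|}\,\|\Pi R'(z_0)B\|=o_P(1).
\]
Also $\|(1-\Pi)(R'(z_1)-R'(E))\|\le C/(\rho E^2)=o(1/E)$. Hence
\[
I+B^tR'(z_1)R'(z_2)B=H+o_P(1)\qquad\text{for }z_1,z_2\in\{z,\lambda\}.
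\]
By the resolvent identity,
\begin{equation}\label{affine}
\rho M_t(z)=\rho M_t(\lambda)+(\zeta-u)H+o_P(1),\qquad\partial_zM_t(z)=H+o_P(1),
\end{equation}
with errors that do not depend on $t$.

\medskip\noindent\emph{Step 2: proof of \eqref{insert}.}
We have $\det(z-A^{e,t})=\det(z-A')\det M_t(z)$. The inverse of $\rho M_t(\lambda)+(\zeta-u)H$ has norm at most $1/|\Im\zeta|$. Taking logarithmic derivatives and using \eqref{affine}, we obtain
\[
\frac1\rho\Big(\Tr(z-A^{e,t})^{-1}-\Tr R'(z)\Big)=\sum_{i=1}^2\frac1{\zeta-u+k_i(t)}+o_P(1),
\]
where $k_1(t),k_2(t)$ are the eigenvalues of $\rho H^{-1/2}M_t(\lambda)H^{-1/2}$.

Recall \eqref{Mt} and that $\rho E\to\infty$. For $t=a_e$, both $k_i$ tend to infinity in probability. For $t=t_\pm$, one is zero and the other tends to infinity. Therefore
\begin{equation}\label{stieltjes}
\frac1\rho\Big(\Tr(z-A^{e,t_\pm})^{-1}-\Tr(z-A)^{-1}\Big)=\frac1{\zeta-u}+o_P(1).
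\end{equation}
Let $F$ be the distribution function of the signed measure $\mathcal P_n(A^{e,t_\pm})-\mathcal P_n(A)-\delta_u$. By interlacing $|F|\le2$, and \eqref{stieltjes} says that $\int F(v)(\zeta-v)^{-2}dv=o_P(1)$.

The functions $(\zeta-v)^{-2}$, with $\zeta\notin\R$, span a dense subspace of the integrable functions with integral zero. Indeed, a bounded function annihilating all of them has a constant Poisson extension, and so is constant. Approximating $\varphi'$ in $L^1$, we get $\int\varphi\,dF=-\int\varphi'F=o_P(1)$. This is \eqref{insert}.

\medskip\noindent\emph{Step 3: the Laplace functional.}
For $0\le r\le1$ put $\Lambda_n(r)=\E e^{-r\xi(A)}$. Apply \eqref{main} with $h(\lambda,A)=\varphi(\rho(\lambda-E))e^{-r\xi(A)}$. The left side is $-\Lambda_n'(r)+o(1)$.

On the right, pairs $(e,\lambda)$ that are not good contribute $o(1)$, by \eqref{wbound} and Lemma \ref{good}(b). All off-diagonal $e$ contribute equally. By Lemma \ref{good}(a), \eqref{insert} and bounded convergence,
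\[
-\Lambda_n'(r)=\Lambda_n(r)\int\varphi(v)e^{-r\varphi(v)}dv+O(K\delta)+o(1),
\]
uniformly in $r$. The function $\Lambda_n$ does not depend on $\delta$, so the total error is $o(1)$. Solving this equation with $\Lambda_n(0)=1$ gives
\[
\Lambda_n(1)\to\exp\Big(-\int(1-e^{-\varphi(v)})\,dv\Big).
\]
This proves the Poisson convergence.

\medskip\noindent\emph{Step 4: the eigenvectors.}
We first check that $H=\theta'(E)I+o_P(1)$. For $\alpha\le2$ this follows from $\|B\|=o_P(E)$. For $\alpha>2$, the matrix $Q=(1-\Pi)R'(E)^2$ is independent of $B$ and has norm $O(1/n)$. Hence $B^tQB=(\Tr Q)I+o_P(1)$, by the weak law of large numbers for the square terms and a variance bound for the others. Wigner's theorem gives $\Tr Q=n\theta'/\theta^2+o_P(1)$, and $n\theta'/\theta^2=\theta'-1$.

The eigenvector of $A^{e,t_\pm}$ at $\lambda$ is proportional to $(v,R'(\lambda)Bv)$, where $v=(1,\pm1)/\sqrt2+o(1)$. By Step 1 this vector has squared norm $\theta'(E)+o_P(1)$. After normalization, its first two coordinates have squares $1/(2\theta'(E))+o_P(1)$.

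Now let $h$ be the indicator that $|\lambda-E|\le l/\rho$ and that the eigenvector at $\lambda$ fails the conclusion of the theorem. By \eqref{wbound}, the right side of \eqref{main} tends to zero. So does the expected number of such eigenvectors.\qed

\section{Poisson statistics when $0<\alpha\le2$}\label{small}

Only Lemma \ref{coupling} remains to be proved. The variance may now be infinite, so we work in $\ell^s$. Fix $s$ with $1/\beta<s<\alpha$, and with $s>1$ if $\alpha>1$. Then $s\ne1$, $\E|a|^s<\infty$ and $n=o(T^s)$. In particular
\[
\|B\|\le\Big(\sum|B_{xy}|^s\Big)^{1/s}=O_P(n^{1/s})=o_P(E).
\]

\subsection{Bounding $A_1$ on $\ell^s$}

\begin{lem}\label{ls}
W.o.p., $\|A_1v\|_s\le T(\log n)^C\|v\|_s$ for all $v$.
\end{lem}

\begin{proof}
If $s<1$, then $\|A_1v\|_s^s\le\|v\|_s^s\max_y\sum_x|A_1(x,y)|^s$. Each sum has independent terms bounded by $T^s$, and has mean $o(T^s)$. It is at most $T^s\log^2n$ w.o.p.

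If $s>1$, split $A_1$ into $O(\log n)$ layers indexed by $u=T,T/2,T/4,\dots$, stopping at the first $u\le1$. Layer $u$ keeps the entries with modulus in $(u/2,u]$, and the last layer keeps all the remaining ones. Put $d=(T/u)^s\ge1$. The expected number of nonzero entries in a row of layer $u$ is at most $Cnu^{-s}\le d$.

Let $Y$ be this layer minus its expectation. The Chernoff and Bernstein inequalities give, w.o.p.,
\[
\|Y\|_{\ell^1\to\ell^1}\le Cud\log^2n,\qquad\|Y\|_{\ell^2\to\ell^2}\le Cu\sqrt d\log^2n.
\]
By Riesz--Thorin interpolation, $\|Y\|_{\ell^s\to\ell^s}\le Cud^{1/s}\log^2n=CT\log^2n$. Sum over the layers, and note that $\|\E A_1\|_{\ell^s\to\ell^s}\le T$ by \eqref{scales}.
\end{proof}

Put $A_0=A-A_3$. On $\Omega$, each row of $A_2-A_3$ has at most $K$ nonzero entries, all of modulus at most $\delta E$. So with probability at least $1-2n^{-10}$, we have $A\in\Omega$ and
\begin{equation}\label{vector}
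\sum_x\Big\|\sum_yA_0(x,y)v_y\Big\|^s\le C_1(\delta E)^s\sum_y\|v_y\|^s
\end{equation}
for all scalars $v_y$, where $C_1$ depends only on $K$ and $s$. The inequality then holds for vectors $v_y$ in any Euclidean space: apply it to their scalar products with a standard Gaussian vector, and average. It also passes to principal submatrices.

\subsection{Proof of Lemma \ref{coupling} when $0<\alpha\le2$}
For $m\le n$, let $A^{[m]}$ be the upper left $m\times m$ block of $A$. Let $G_x$ be the $x$-th column of $(z_0-A^{[m]})^{-1}$, and set
\[
\nu_x=\|G_x\|\le\rho,\qquad\Phi_m=\E\sum_{x\le m}\nu_x^s.
\]
For independent copies $a_x$ of $a$ and fixed vectors $v_x$,
\begin{equation}\label{type}
\E\Big\|\sum_xa_xv_x\Big\|^s\le C\sum_x\|v_x\|^s.
\end{equation}
For $s<1$ this is subadditivity. For $1<s<2$ it follows from symmetrization and Jensen's inequality, since $a$ is centered. Thus $\E\|R'(z_0)B\|^s\le C\Phi_{n-2}$, and it is enough to show that $\Phi_{n-2}\to0$. We shall prove that, for some $\eta_n\to0$,
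\begin{equation}\label{recursion}
\Phi_m\le\eta_n(1+\Phi_{m-2}),\qquad n/2\le m\le n.
\end{equation}
As $\Phi_m\le n$ for all $m$, iteration then gives $\Phi_{n-2}\le2\eta_n+n\eta_n^{n/5}\to0$.

\medskip\noindent\emph{Step 1: reduction to large entries.}
The vector $z_0G_x-\sum_ya_{xy}G_y$ is the $x$-th coordinate vector. In each component of $\mathcal G$ restricted to $\{1,\dots,m\}$, isolated vertices included, choose a vertex $x$ that maximizes $\nu_x$. If $a_{xx}$ is large, use $\nu_x\le\rho$. Otherwise maximality gives
\[
E\nu_x\le1+\Big\|\sum_yA_0(x,y)G_y\Big\|+\sum_{y\ne x:\ a_{xy}\text{ large}}|a_{xy}|\min(\nu_x,\nu_y).
\]
Raise this to the power $s$ and sum over the components, each of which has at most $K$ vertices. On the event where \eqref{vector} holds and $A\in\Omega$, we obtain
\begin{align*}
\sum_x\nu_x^s\le C_2\Big(&\frac n{E^s}+\delta^s\sum_x\nu_x^s+\rho^s\,\#\{x:a_{xx}\text{ large}\}\\
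&+\sum_{x<y:\ a_{xy}\text{ large}}\frac{|a_{xy}|^s}{E^s}\min(\nu_x,\nu_y)^s\Big),
\end{align*}
where $C_2$ depends only on $K$ and $s$. The statement of the lemma does not involve $\delta$, so we may take $C_2\delta^s\le1/2$ and absorb the second term. The first term, the third term and the exceptional event contribute $o(1)$ in expectation. Hence
\begin{equation}\label{reduced}
\Phi_m\le o(1)+\frac{Cn^2}{E^s}\,\E\Big[|a_{12}|^s\indi_{|a_{12}|>\delta E}\min(\nu_1,\nu_2)^s\Big].
\end{equation}

\medskip\noindent\emph{Step 2: averaging over $t=a_{12}$.}
Define $B$, $R'$ and $M_t$ as in Section \ref{large}, now for $A^{[m]}$. Write
\[
M_t(z_0)=\begin{pmatrix}m_1&-\omega\\-\omega&m_2\end{pmatrix},\qquad\Gamma=1+\|R'(z_0)B\|^2.
\]
The quantities $m_1$, $m_2$, $\omega-t$ and $\Gamma$ do not depend on $t$. By \eqref{type}, $\E\Gamma^{s/2}\le C(1+\Phi_{m-2})$.

For $x=1,2$ we have $G_x=(v,R'(z_0)Bv)$, where $v$ is the $x$-th column of $M_t(z_0)^{-1}$. These two columns are $(m_2,\omega)$ and $(\omega,m_1)$, divided by $m_1m_2-\omega^2$. Choose $r$ with $r^2=m_1m_2$. Since $\min(|m_1|,|m_2|)\le|r|$,
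\[
\min(\nu_1,\nu_2)^2\le\Gamma\,\frac{|r|^2+|\omega|^2}{|r^2-\omega^2|^2}
=\frac\Gamma2\Big(\frac1{|\omega-r|^2}+\frac1{|\omega+r|^2}\Big).
\]
Write $\omega\mp r=t-\zeta_\pm$. The numbers $\zeta_\pm$ are the complex values of the entry $t$ at which $z_0-A^{[m]}$ is singular. The Hermitian imaginary part of that matrix is positive definite when $|\Im t|<1/\rho$. Therefore $|\Im\zeta_\pm|\ge1/\rho$.

It follows that the last term in \eqref{reduced} is at most $C(1+\Phi_{m-2})$ times
\[
\sup_{|\Im\zeta|\ge1/\rho}\ \frac{n^2}{E^s}\int_{|t|>\delta E}\frac{|t|^sf(t)}{|t-\zeta|^s}\,dt.
\]
On the domain of integration, $n^2E^{-s}|t|^sf(t)\le C\rho$. If $s>1$, the supremum is thus at most $C\rho\cdot\rho^{s-1}\to0$.

If $s<1$, the region $|t-\Re\zeta|\le E$ contributes at most $C\rho E^{1-s}$. Its complement contributes at most $n^2E^{-2s}\int_{\delta E}^\infty t^sg(t)\,dt\le C\rho E^{1-s}$. By \eqref{scales}, $\rho E^{1-s}\le nE^{-s}\to0$.

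This proves \eqref{recursion} and the lemma, and completes the proof of Theorem \ref{poisson}.\qed

\section{GOE statistics when $1<\alpha<3$}\label{sine}

We now assume $\rho\ge n^\epsilon$, which for admissible $E$ forces $1<\alpha<3$. Our GOE matrices have variance $1$ off the diagonal and $2$ on it. We use the following case of the fixed energy theorem of Landon, Sosoe and Yau.

\begin{prop}[{\cite[Theorem 2.2]{LSY}}]\label{dbm}
Let $\hat V$ be a deterministic real symmetric $N\times N$ matrix, and put $m(\zeta)=N^{-1}\Tr(\hat V-\zeta)^{-1}$. Suppose that for fixed $c,C>0$,
\[
N^{c-1}\le\eta_*\le N^{-c},\qquad r\le N^{-c},\qquad N^c\eta_*\le t\le N^{-c}r^2,\qquad\|\hat V\|\le N^C,
\]
and that $c\le\Im m(\zeta)\le C$ for $|\Re\zeta|\le r$ and $\eta_*\le\Im\zeta\le10$. Let $\varrho_t$ be the density at $0$ of the free convolution of the spectral measure of $\hat V$ with the semicircle law of variance $t$. If $Z$ is a GOE matrix, then all correlation functions of the eigenvalues of $N\varrho_t(\hat V+\sqrt{t/N}Z)$ converge to those of $\mathrm{Sine}_1$, against smooth compactly supported test functions.
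\end{prop}

The proposition cannot be applied directly to a rescaling of $A$, because only a vanishing fraction of the spectrum lies near $E$. We first extract a Gaussian component, and then remove the rest of the spectrum.

\subsection{Extracting a Gaussian component}
Put $\tau=1/\rho\le n^{-\epsilon}$. Fix an integer $k$ with $\epsilon(k+1)>2$, and set
\[
f_\tau=\sum_{j=0}^k\frac{(-\tau/2)^j}{j!}f^{(2j)}.
\]
The smoothness assumption gives $f_\tau=(1+O(\tau))f$. Integration by parts shows that $f_\tau$ is a centered probability density. If $P_\tau$ denotes convolution with the Gaussian law of variance $\tau$, then
\[
\partial_\tau(P_\tau f_\tau)=\frac{(-\tau/2)^k}{2\,k!}P_\tau f^{(2k+2)},\qquad\text{so}\qquad\|P_\tau f_\tau-f\|_{L^1}\le C\tau^{k+1}=o(n^{-2}).
\]
Let $V$ be symmetric with independent entries, of density $f_\tau$ off the diagonal and $f_{2\tau}$ on it. Let $Z$ be an independent GOE matrix. The total variation distance between the laws of $A$ and $V+\sqrt\tau Z$ tends to zero, so we study the latter matrix.

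By the convention of Section \ref{trunc}, Theorem \ref{local} holds for $V$. It holds along every sequence of energies in $J_0$, hence uniformly on $J_0$. Apply it to a partition of $J_0$ into intervals of length about $\rho^{-1}\log^2n$, and let $\gamma\to0$ slowly. With probability $1-o(1)$, the number of eigenvalues of $V$ in $I$ satisfies
\begin{equation}\label{counts}
N_V(I)=(1+o(1))\int_I\rho(\lambda)\,d\lambda\quad\text{for all intervals }I\subset J_0\text{ with }|I|\ge\rho^{-1}\log^3n.
\end{equation}
We condition on such a $V$.

\subsection{Removing the rest of the spectrum}
By orthogonal invariance of $Z$, we may take $V$ diagonal. Let $V_{\rm in}$ carry its $N\asymp E\rho$ eigenvalues in $J_0$, in increasing order, and write
\[
V+\sqrt\tau Z=\begin{pmatrix}V_{\rm in}+\sqrt\tau Z_{\rm in}&\sqrt\tau B^t\\ \sqrt\tau B&V_{\rm out}+\sqrt\tau Z_{\rm out}\end{pmatrix},
\qquad Q(\lambda)=(\lambda-V_{\rm out}-\sqrt\tau Z_{\rm out})^{-1}.
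\]
W.o.p., $\|B\|$ and $\|Z_{\rm out}\|$ are at most $3\sqrt n\le3E$. For $|\lambda-E|\le c_0E/4$ we then have
\[
\|Q(\lambda)\|\le C/E,\qquad\|\tau B^t(Q(\lambda)-Q(E))B\|\le C\tau|\lambda-E|.
\]
Inertia is additive under Schur complements. So in this range the number of eigenvalues of $V+\sqrt\tau Z$ above $\lambda$ equals that of $V_{\rm in}+\sqrt\tau Z_{\rm in}+\tau B^tQ(\lambda)B$, plus a number independent of $\lambda$. Put
\[
V_1=V_{\rm in}+\tau B^tQ(E)B.
\]
By Weyl's inequality, up to a shift of labels, the eigenvalues of $V+\sqrt\tau Z$ and of $V_1+\sqrt\tau Z_{\rm in}$ within $O(1/\rho)$ of $E$ differ by $O(\tau/\rho)=o(1/\rho)$. It is therefore enough to treat $V_1+\sqrt\tau Z_{\rm in}$, in which the two terms are independent.

\begin{lem}\label{regular}
W.o.p., uniformly for $z=x+iy$ with $|x-E|\le c_0E/4$ and $\sqrt\tau\le y\le10N/\rho$,
\[
\Im\Tr(V_1-z)^{-1}\asymp\rho,\qquad|\Tr(V_1-z)^{-1}|\le C\rho\log n.
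\]
If in addition $z-E=o(E)$, then $\Im\Tr(V_1-z)^{-1}=(\pi+o(1))\rho$.
\end{lem}

\begin{proof}
Write $Q=Q(E)$ and $V_1=V_0+\Sigma$, where
\[
V_0=V_{\rm in}+\tau(\Tr Q)I,\qquad\Sigma=\tau\big(B^tQB-(\Tr Q)I\big).
\]
The shift $\tau\Tr Q$ is $O(\tau n/E)=o(E)$, and $y\rho\ge n^{\epsilon/2}$. So \eqref{counts} gives all the assertions for $V_0$. It also gives $\Tr\Delta^2\le C\rho\log n$, where $\Delta=|V_0-z|^{-1/2}$.

Condition on $Q$, and let $U$ be a set of indices. For a unit vector $v$ supported on $U$, the vector $Bv$ is standard Gaussian. Bernstein's inequality for Gaussian quadratic forms, with a net of $9^{|U|}$ such vectors, shows that w.o.p.
\[
\|\Sigma_U\|\le C\tau\|Q\|\sqrt{n|U|}\log n\le C\tau\sqrt{|U|}\log n.
\]
Here we used $|U|\log^2n\le n$, which follows from \eqref{scales}. By a union bound, the estimate holds simultaneously for all intervals $U$ of indices.

Group the indices into $O(\log n)$ shells, on the $j$-th of which $|(V_0)_{ii}-z|\asymp2^jy$. By \eqref{counts}, the shells up to the $j$-th lie in an interval of at most $C\rho2^jy$ indices. For $j'\le j$, the $(j,j')$ block of $\Delta\Sigma\Delta$ therefore has norm at most
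\[
\frac{C\tau\sqrt{\rho2^jy}\,\log n}{\sqrt{2^jy}\,\sqrt{2^{j'}y}}\le C\tau\sqrt{\rho/y}\,\log n\le C\tau^{1/4}\log n.
\]
Hence $\|\Delta\Sigma\Delta\|\le C\tau^{1/4}\log^3n$. The matrix $O=\Delta(V_0-z)\Delta$ is unitary, and $(V_1-z)^{-1}=\Delta(O+\Delta\Sigma\Delta)^{-1}\Delta$. It follows that
\[
|\Tr(V_1-z)^{-1}-\Tr(V_0-z)^{-1}|\le2\|\Delta\Sigma\Delta\|\Tr\Delta^2=o(\rho).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{goe}}
Condition on $B$ and $Z_{\rm out}$ satisfying the norm bounds above and Lemma \ref{regular}. Set
\[
\hat V=\frac\rho N(V_1-E),\qquad t=\frac\rho N,\qquad\eta_*=\frac{\sqrt\rho}N,\qquad r=N^{-1/8}.
\]
Since $\tau=1/\rho$,
\[
\rho\,(V_1+\sqrt\tau Z_{\rm in}-E)=N\big(\hat V+\sqrt{t/N}\,Z_{\rm in}\big),\qquad m(\zeta)=\frac1\rho\Tr\big(V_1-E-\zeta/t\big)^{-1}.
\]
We have $\|\hat V\|=O(1)$ and $N\eta_*=t/\eta_*=\sqrt\rho\ge N^{\epsilon/2}$. Also $t\asymp1/E\le N^{-1/2}$. Together with Lemma \ref{regular}, this verifies the hypotheses of Proposition \ref{dbm}.

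It remains to compute $\varrho_t$. Consider the rectangle $|\Re\zeta|\le t\log^2n$, $t\le\Im\zeta\le4t$. On it, Lemma \ref{regular} gives $|m|\le C\log n$ and $\Im m=\pi+o(1)$. So $\zeta\mapsto tm(\zeta)$ maps the rectangle into itself, and has a fixed point $\zeta_0$ by Brouwer's theorem. By Biane's description of free convolution with a semicircle law \cite{Bia}, a solution of $\zeta_0=tm(\zeta_0)$ in the upper half plane determines the density at $0$ through $\pi\varrho_t=\Im m(\zeta_0)$. Thus $\varrho_t=1+o(1)$.

Proposition \ref{dbm} now shows that the correlation functions of the eigenvalues of $\rho(V_1+\sqrt\tau Z_{\rm in}-E)$ converge to those of $\mathrm{Sine}_1$. That process is determined by its correlation functions, so convergence in distribution follows. This holds along every sequence of conditioned values in events of probability $1-o(1)$, and hence also without conditioning.\qed

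\end{document}
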